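# On supercongruences for binomial sums and motivic periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a(n)$ be a multiple binomial sum. A *certificate* for the congruence $a(p)\equiv0\pmod{p^r}$ is an identity $a(n)=n^rb(n)$, valid for all large integers $n$, in which $b(n)$ is a binomial sum with no denominator divisible by $n$. Such identities can be checked by creative telescoping. We determine which congruences have certificates: binomial sums modulo certified congruences are isomorphic to the de Rham periods of mixed motives over $\mathbb Q$ modulo the Hodge filtration. Thus every truncated binomial sum is governed by the crystalline Frobenius modulo every power of $p$, every Frobenius matrix arises in this way, and every supercongruence of motivic origin has a proof by telescoping. It follows that Rosen's strong period conjecture holds if and only if every true supercongruence for binomial sums has a certificate.

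*2020 Mathematics Subject Classification.* Primary 11B65; Secondary 11A07, 14C15, 14F30, 33F10.

## 1. Introduction

For a prime $p>3$, one of the supercongruences predicted by Rodriguez-Villegas [RV] reads
$$\sum_{k=0}^{p-1}\frac{\binom{2k}k^2\binom{3k}k}{108^k}\equiv\begin{cases}4x^2-2p\pmod{p^2}&\text{if }p=x^2+3y^2,\\0\pmod{p^2}&\text{if }p\equiv2\pmod3.\end{cases}\tag{1.1}$$
The right-hand side is a coefficient of a newform, hence a trace of Frobenius. Mortenson [M] obtained part of (1.1) and of two companion congruences from Gauss sums. Z.-W. Sun [Su2] settled the remaining cases, with Zeilberger's algorithm as his main tool. Since then the subject has advanced both through Frobenius and modular forms (see, e.g., [LTYZ] and [B]) and through summation identities (see, e.g., [GZ]).

This raises three general questions. Is every truncated binomial sum governed by Frobenius? Does every Frobenius occur? Which supercongruences can be proved by identities? We answer all three, for congruences that hold at all sufficiently large primes.

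We identify two sequences if they agree for all large $n$. A *linear form* is a polynomial of degree at most one in $(n,\mathbf k)=(n,k_1,\ldots,k_d)$ with integer coefficients. A *binomial sum* is a $\mathbb Q$-linear combination of sequences
$$\sum_{\mathbf k\in\Delta(n)}c_0^nc_1^{k_1}\cdots c_d^{k_d}\binom{L_1}{L_1'}\cdots\binom{L_e}{L_e'}\frac1{N_1\cdots N_b}.\tag{1.2}$$
Here $c_i\in\mathbb Q^\times$, the $L_i,L_i',N_j$ are linear forms, and $\binom L{L'}$ is the coefficient of $x^{L'}$ in $(1+x)^L$. The set $\Delta(n)\subset\mathbb Z^d$ is defined by finitely many inequalities between linear forms, including bounds $|k_i|\le Cn$, and no $N_j$ vanishes on it.

We call (1.2) *regular* if $n\nmid N_j$ on $\Delta(n)$ for every $j$. Let $\mathcal S$ be the ring of binomial sums, and let $\mathcal B$ be the subring spanned by the regular ones. Separating the finitely many cases $N_j=in$, we see that (1.2) lies in $n^{-b}\mathcal B$. Thus $\mathcal S=\mathcal B[1/n]$.

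*Remark* 1.1. The ring $\mathcal S$ contains the multiple harmonic sums and the Apéry numbers. It also contains the truncations, at $\lfloor cn\rfloor$ for rational $c>0$, of all series ${}_{m+1}F_m$ with rational parameters and argument. Indeed, Lagrange inversion expresses $(\alpha)_k/k!$ as a binomial sum in $k$, and $k!/(\beta)_{k+1}=\sum_j(-1)^j\binom kj/(\beta+j)$.

An element of $\mathcal B$ is $p$-integral at $n=p$ for every large prime $p$. So an identity
$$a(n)=n^rb(n)\qquad\text{with }b\in\mathcal B\tag{1.3}$$
proves that $a(p)\equiv0\pmod{p^r}$ for all large $p$. We call (1.3) a *certificate* for this congruence. For example, an identity of K. Andersen (see [Su1]) can be written as
$$\sum_{k=0}^{n-1}(21k+8)\binom{2k}k^3=4n\bigg(2+n^2\sum_{k=1}^{n-1}\frac{\binom{n-1}{k-1}^2}{k^2}\bigg)\bigg(1+n^2\sum_{k=1}^{n-1}\frac{\binom{n+k-1}{k-1}^2}{k^2}\bigg).$$
It certifies that the left-hand side is $8p$ modulo $p^3$ when $n=p$. Any proposed identity (1.3) can be decided by creative telescoping ([Z], [WZ]). Hence a machine will find a certificate whenever one exists.

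Now we describe the geometric side, following [HM] and [R2]. A *motive* will mean a Nori motive over $\mathbb Q$, and we identify it with its de Rham realization. Let $G$ be the corresponding motivic Galois group. A point of $G$ is a family of automorphisms of the spaces $H^i_{\rm dR}(X,Y)$ that respects pull-backs, connecting homomorphisms and products. The ring $\mathcal P=\mathcal O(G)$ of *de Rham periods* is spanned by the matrix coefficients
$$\gamma\mapsto\lambda(\gamma v)\qquad(H\text{ a motive},\ v\in H,\ \lambda\in H^\vee).$$
Its relations are the de Rham version of the rules of Kontsevich and Zagier [KZ]. Let $\mathbb L\in\mathcal P$ be the character of $H^1(\mathbb G_m)$. Let $\mathrm{Fil}^r\mathcal P$ be spanned by the matrix coefficients with $v$ in the $r$th step of the Hodge filtration.

For all large $p$, a given motive carries a crystalline Frobenius $F_p$ (see [CLM] and [R2]). So each $\xi\in\mathcal P$ has a value $\xi(F_p)\in\mathbb Q_p$ for all large $p$. By Mazur's theorem, $p^r$ divides this value if $\xi\in\mathrm{Fil}^r\mathcal P$. These are the congruences *of motivic origin*. Rosen's strong sequential period conjecture [R2, Conjecture 2], for Nori motives, says that there are no others:
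$$\xi(F_p)\equiv0\pmod{p^r}\ \text{ for all large }p\quad\Longrightarrow\quad\xi\in\mathrm{Fil}^r\mathcal P.\tag{1.4}$$

Put $\widehat{\mathcal B}=\varprojlim\mathcal B/n^r\mathcal B$ and $\widehat{\mathcal S}=\widehat{\mathcal B}[1/n]$, so that $\widehat{\mathcal S}/n^r\widehat{\mathcal B}=\mathcal S/n^r\mathcal B$. Our first theorem constructs a Frobenius attached to the variable $n$, with binomial sums as its entries.

**Theorem 1.1.** *There is a ring homomorphism $\Phi:\mathcal P\to\widehat{\mathcal S}$ with the following properties for all $r\in\mathbb Z$.*

(i) *We have $\Phi(\mathbb L)=n$ and $\Phi(\mathrm{Fil}^r\mathcal P)\subset n^r\widehat{\mathcal B}$.*

(ii) *If $a\in\mathcal S$ and $a\equiv\Phi(\xi)\pmod{n^r\widehat{\mathcal B}}$, then $a(p)\equiv\xi(F_p)\pmod{p^r}$ for all large primes $p$.*

The second theorem says that these entries account for all binomial sums.

**Theorem 1.2.** *For every $a\in\mathcal S$ and $r\in\mathbb Z$ there is $\xi\in\mathcal P$ with $a\equiv\Phi(\xi)\pmod{n^r\widehat{\mathcal B}}$.*

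The third theorem says that the relations on the two sides are the same.

**Theorem 1.3.** *For every $r\in\mathbb Z$, the map $\Phi$ induces an isomorphism*
$$\mathcal P/\mathrm{Fil}^r\mathcal P\ \cong\ \mathcal S/n^r\mathcal B.\tag{1.5}$$
*In particular, with $a$ and $\xi$ as in Theorem 1.2, the congruence $a(p)\equiv0\pmod{p^r}$ has a certificate if and only if $\xi\in\mathrm{Fil}^r\mathcal P$. Also, $(\mathcal B/n\mathcal B)\otimes\mathbb C$ is isomorphic to the coordinate ring of the kernel of $\mathbb L:G_{\mathbb C}\to\mathbb G_m$.*

Applying Theorem 1.1 to the trace on Scholl's motive [Sc], we see that every rational newform satisfies congruences like (1.1), to any order.

**Corollary 1.1.** *Let $\sum c(m)q^m$ be a newform of weight at least $2$ with rational coefficients, and let $r\ge1$. Then there is $b\in\mathcal B$ with $b(p)\equiv c(p)\pmod{p^r}$ for all large primes $p$.*

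Theorem 1.1(ii) and (1.5) together yield the following result.

**Corollary 1.2.** *Conjecture* (1.4) *holds if and only if every congruence $a(p)\equiv0\pmod{p^r}$, with $a\in\mathcal S$, that is true for all large primes $p$ has a certificate.*

*Remark* 1.2. Theorems 1.1–1.3 are unconditional. We do not prove (1.4).

*Remark* 1.3. The closest earlier work is Rosen's. For mixed Tate motives over $\mathbb Z$, he showed in [R1], using results of Jarossay and Yasuda, that the completed ring of Frobenius periods is the algebra generated topologically by multiple harmonic sums and powers of $p$. He also obtained a Galois theory of supercongruences for that algebra, assuming his period conjecture. Theorems 1.1(ii) and 1.2 give the corresponding description for all motives, and Section 4 constructs a Galois action on certified congruences without any conjecture. Formulae for Frobenius on hypersurfaces in terms of coefficients of powers of a polynomial go back to Dwork; see also [H] and [BV].

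Sections 2, 3 and 4 contain the proofs of the three theorems, in order. The last one depends on Ayoub's relative Kontsevich–Zagier theorem [A].

## 2. Proof of Theorem 1.1

A hat denotes $n$-adic completion, and $C$ denotes a positive integer independent of $n$.

If some of the $k_i$ in a regular sum are left unsummed, we obtain a function $u(n,\mathbf k)$. Linear combinations of such functions will be called *regular arrays*. They are stable under products, summation, restriction by linear inequalities, and substitution of linear forms for the $k_i$ inside a box $|k_i|\le Cn$. The numbers $n/j$ with $1\le j\le Cn$ form a regular array. By the multinomial theorem, so do the coefficients of $g^k$ with $0\le k\le Cn$, for any fixed Laurent polynomial $g$.

For a finitely generated $\mathbb Q$-algebra $A$, let $A^\sharp$ be the ring of sequences
$$\sum_{\mathbf k\ge0}u(n,\mathbf k)\,a_1^{k_1}\cdots a_m^{k_m}\qquad(a_i\in A,\ u\text{ a regular array}).$$
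It is functorial in $A$. We have $\mathbb Q^\sharp=\mathcal B$, and $\mathbb Q[x_1,\ldots,x_d]^\sharp$ consists of the polynomials whose coefficients form a regular array. For a finitely generated $A$-module $M$, let $M^\sharp$ be the $A^\sharp$-span of $M$ among the $M$-valued sequences. The exterior derivative preserves the modules $(\Omega^i_A)^\sharp$, so they form a complex $\Omega_A^\sharp$. Since $\binom nk=\frac nk\binom{n-1}{k-1}$,
$$a\mapsto a^n\quad\text{is a homomorphism of }\mathbb Q\text{-algebras }A\to A^\sharp/nA^\sharp.\tag{2.1}$$

**Lemma 2.1.** (i) *The functor $M\mapsto M^\sharp$ is exact.*

(ii) *Let $\mathcal F$ be a coherent sheaf on a variety $X$. The groups $\mathcal F(V)^\sharp$, for $V$ affine open, define a sheaf $\mathcal F^\sharp$ with no higher cohomology on affine open sets.*

(iii) *If $X$ is projective, then $H^i(X,\mathcal F^\sharp)=H^i(X,\mathcal F)\otimes\mathcal B$.*

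*Proof.* (i) We may take $A=\mathbb Q[x_1,\ldots,x_d]$. The functor preserves injections, so it suffices to show that the surjection $A^\sharp\otimes_AM\to M^\sharp$ is injective. We use induction on $d$. The property holds for $M=A$ and is stable under extensions. After a linear change of variables, we may therefore assume that $M$ is killed by a polynomial $g$ that is monic of degree $e$ in $x_d$.

The quotient of $x_d^k$ on division by $g$ is the polynomial part of $x_d^{k-e}\sum_{j\le k}(1-g/x_d^e)^j$. Its coefficients form a regular array. Hence $A^\sharp/gA^\sharp=\bigoplus_{i<e}Q^\sharp x_d^i$, where $Q=\mathbb Q[x_1,\ldots,x_{d-1}]$. So $A^\sharp\otimes_AM=Q^\sharp\otimes_QM$, and the induction hypothesis applies.

(ii) The module $M[1/f]^\sharp$ is the localization of $M^\sharp$ at $f^n\in A^\sharp$. If $\sum_{i=1}^mg_if_i=1$, then expanding the $mn$th power of this equation shows that the $f_i^n$ generate the unit ideal of $A^\sharp$. So the augmented Čech complex of every finite principal covering is exact, which gives (ii).

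(iii) We may take $X=\mathbb P^N$. By (i) and the syzygy theorem, we may take $\mathcal F=\mathcal O(j)$. Split the standard Čech complex according to which exponents of a monomial are negative. Regular arrays can be restricted to each of these finitely many regions, so the usual computation applies. The regions that contribute to cohomology contain only finitely many monomials. ∎

**Lemma 2.2.** *Let $A$ be étale over $\mathbb Q[z_1,\ldots,z_d]$, and put $\partial=\partial/\partial z_1$. For $a_1,\ldots,a_m\in A$ and any regular array $u$, we have*
$$\sum_{j,\mathbf k\ge0}u(n,j,\mathbf k)\,\frac{\partial^j}{j!}\big(a_1^{k_1}\cdots a_m^{k_m}\big)\in A^\sharp.$$

*Proof.* Write $A=\mathbb Q[z,y_1,\ldots,y_e]/(f_1,\ldots,f_e)$ with $J=(\partial f_i/\partial y_l)$ invertible over $A$. Put $z'=(z_1+T,z_2,\ldots,z_d)$ and $h(T,\eta)=\eta-J^{-1}f(z',y+\eta)$. The components of $h$ lie in the ideal $(T)+(\eta)^2$ of $A[T,\eta]$. The Taylor expansion of $y$ is $y+\eta(T)$, where $\eta=h(T,\eta)$. By the multivariate Lagrange formula (see [G]), every polynomial $g$ satisfies
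$$\frac{\partial^jg}{j!}=\sum_{\mathbf l\ge0}\,[T^j\eta^{\mathbf l}]\ g(z',y+\eta)\,h^{\mathbf l}\det\Big(I-\frac{\partial h}{\partial\eta}\Big).$$
Giving $T$ weight $2$ and each $\eta_i$ weight $1$, we see that only $|\mathbf l|\le2j$ contributes. For $g=a_1^{k_1}\cdots a_m^{k_m}$, we are extracting coefficients from products of powers of fixed polynomials over $A$. The multinomial theorem now gives the result. ∎

The next lemma is modelled on the pole order estimate in [AKR].

**Lemma 2.3.** *Let $A$ be smooth. The kernel and cokernel of $H^i(\Omega_A)\otimes\mathcal B\to H^i(\Omega_A^\sharp)$ are killed by a power of $n$. Moreover, $\Omega_A\otimes\widehat{\mathcal S}\to\widehat{\Omega_A^\sharp}[1/n]$ is a quasi-isomorphism.*

*Proof.* Write $\operatorname{Spec}A=X\setminus D$, where $X$ is smooth and projective and $D=D_1\cup\cdots\cup D_l$ has simple normal crossings. Let $\mathcal K_i$ be the direct image on $X$ of the restriction of $\Omega_X(\log D)^\sharp$ to $X\setminus(D_1\cup\cdots\cup D_i)$. By Lemma 2.1, the hypercohomology of $\mathcal K_0$ is $H^*(\Omega_A)\otimes\mathcal B$, and that of $\mathcal K_l$ is $H^*(\Omega_A^\sharp)$. For the first assertion, it suffices to show that $n$ kills the cohomology sheaves of $\mathcal K_i/\mathcal K_{i-1}$.

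Choose local étale coordinates adapted to $D$, with $z$ defining $D_i$. Let $\delta=z\,\partial/\partial z$ act by Lie derivative and let $\iota$ be the contraction with this vector field, so that $\delta=d\iota+\iota d$. Let $\omega$ be a local section of $\mathcal K_i$ with $d\omega\in\mathcal K_{i-1}$. Choose $m=Cn$ with $z^m\omega\in\mathcal K_{i-1}$. Then
$$n=n\binom{\delta+m}m-\delta T,\qquad\text{where }T=\sum_{j=1}^m\frac nj\binom{\delta+j-1}{j-1}.$$
On the coefficients of logarithmic forms, $\binom{\delta+j}j$ acts as $\frac1{j!}(\partial/\partial z)^jz^j$. By Lemma 2.2, $T$ preserves $\mathcal K_i$ and $\mathcal K_{i-1}$, and $\binom{\delta+m}m\omega\in\mathcal K_{i-1}$. Since $T$ commutes with $d$, we get $n\omega\equiv-d(\iota T\omega)\pmod{\mathcal K_{i-1}}$.

Now choose closed forms representing a basis of $H^*(\Omega_A)$. The cone of the resulting map $H^*(\Omega_A)\otimes\mathcal B\to\Omega_A^\sharp$ has no $n$-torsion, and its cohomology is killed by a power of $n$. Completion does not change the cohomology of such a complex. This gives the second assertion. ∎

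**Lemma 2.4.** *Every motive is a subquotient of a direct sum of Tate twists of motives of type* (a), *and also of a direct sum of Tate twists of motives of type* (b):

(a) *$H^i(X,D)$, with $X$ smooth and projective and $D$ a simple normal crossings divisor;*

(b) *$H^d(U)$, with $U=\operatorname{Spec}\mathbb Q[x_1^{\pm1},\ldots,x_d^{\pm1},1/f]$, where $f$ is a polynomial and $f(0)=1$.*

*Proof.* By [HM, Chapter 9] and resolution of singularities, the assertion holds for the motives $H^i(X,Y)$ with $X$ smooth and quasi-projective and $Y$ a simple normal crossings divisor. We first eliminate $Y$.

Write $Y=Y_1\cup Z$, where the component $Y_1$ is cut out by a section $\sigma$ of a line bundle $L$. Let
$$X'=\{(u,v)\in\mathbb A^1\times L:uv=\sigma\}.$$
This variety is smooth. Let $Z'$ be the preimage of $Z$, and put $X_1=\{u=1\}\cong X$ and $Y'=\{v=0\}\cong Y_1\times\mathbb A^1$. Consider
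$$H^*(X',Z'\cup X_1)\leftarrow H^*(X',Z'\cup X_1\cup Y')\to H^*(X\times\mathbb G_m,\ (Y\times\mathbb G_m)\cup X_1),$$
where the second map is restriction to $u\ne0$. The first map is bijective because $H^*(\mathbb A^1,\{1\})=0$. The second is bijective by the Gysin sequence, because $\{u=0\}$ is a line bundle over $Y_1$ whose zero section is its intersection with $Y'$. As $X'$ retracts onto $X_1$, the motive $H^i(X,Y)(-1)$ is a direct summand of $H^{i+1}(X',Z')$. By induction, the assertion holds for the motives $H^i(X)$ with $X$ smooth and quasi-projective. Applying this to dual motives and using Poincaré duality, we get (a).

For (b), Jouanolou's device lets us assume that $X\subset\mathbb A^m$ is closed of codimension $c\ge1$, with equations $f_j$. Then $H^i(X)(-c)\cong H^d(\mathbb A^m\setminus X)$, where $d=i+2c-1$. Put $f=\sum u_jf_j$ with new variables $u_j$. We have $\{f\ne0\}\cong\mathbb G_m\times\{f=1\}$, and $\{f=1\}$ is an affine bundle over $\mathbb A^m\setminus X$. So our motive embeds in $H^d(\{f\ne0\})$.

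By the affine Lefschetz theorem, it embeds further in $H^d(V)$, where $V$ is the intersection of $\{f\neq0\}$ with a general affine subspace of dimension $d$. For a general hyperplane $W$, the same theorem shows that $H^{d-2}(V)\to H^{d-2}(V\cap W)$ is onto. As $W$ is a principal divisor, the Gysin map vanishes, and $H^d(V)\to H^d(V\setminus W)$ is injective. Remove $d$ general hyperplanes and take them as coordinate hyperplanes. ∎

*Proof of Theorem* 1.1. For a smooth algebra $A$, let $P$ be the polynomial ring on symbols $[a]$, $a\in A$, and let $I=\ker(P\to A)$. Filter $\Omega_P$ by $\mathrm{Fil}^m\Omega_P^q=I^{m-q}\Omega_P^q$, and put
$$\Omega_A^{\inf}=\varprojlim_m\Omega_P/\mathrm{Fil}^m.$$
By the formal Poincaré lemma, $\Omega_A^{\inf}\to\Omega_A$ is a filtered quasi-isomorphism (see [Ha] and [Bh]). The infinitely many variables cause no difficulty, since each $\Omega_P/\mathrm{Fil}^m$ is a filtered colimit over finite generating sets.

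Define $\varphi:\Omega_P\to\Omega_A^\sharp$ by $[a]\mapsto a^n$ and $d[a]\mapsto na^{n-1}da$. By (2.1) we have $\varphi(I)\subset nA^\sharp$, and so
$$\varphi(\mathrm{Fil}^m)\subset n^m\Omega_A^\sharp.\tag{2.2}$$
With Lemma 2.3, we obtain maps of differential graded algebras, functorial in $A$:
$$\Omega_A\xleftarrow{\ \sim\ }\Omega_A^{\inf}\xrightarrow{\ \varphi\ }\widehat{\Omega_A^\sharp}[1/n]\xleftarrow{\ \sim\ }\Omega_A\otimes\widehat{\mathcal S}.\tag{2.3}$$

The de Rham cohomology of any pair $(X,Y)$, with its pull-backs, connecting homomorphisms and products, is computed from hypercoverings by smooth affine varieties (see [HM, Chapter 3]). Any two of these are dominated by a third. So (2.3) defines endomorphisms $F$ of the modules $H^i_{\rm dR}(X,Y)\otimes\widehat{\mathcal S}$ that respect these operations.

Suppose that a diagram of smooth algebras has compatible homomorphisms $\phi:A\to\widehat{A^\sharp}$ lifting (2.1). Then *$F$ is induced by $\phi$*. To see this, replace $P$ by $P\otimes A$, and use $\varphi$ on the first factor and $\phi$ on the second. The resulting complex receives quasi-isomorphisms from both $\Omega_A^{\inf}$ and $\Omega_A$.

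In particular, $F=n$ on $H^1(\mathbb G_m)$. Now $\mathcal P$ is obtained by inverting $\mathbb L$ in the ring of matrix coefficients of the $H^i_{\rm dR}(X,Y)$. The only relations in that ring are bilinearity and those given by the three operations above [HM, Chapters 8 and 13]. Thus $F\in G(\widehat{\mathcal S})$, and we put $\Phi(\xi)=\xi(F)$.

The Hodge filtration is exact, and both $F$ and $F_p$ respect subquotients and twists. So it suffices to check (i) and (ii) for $H=H^i(X,D)$ as in Lemma 2.4(a). Write $\operatorname{Tot}$ for the total complex over the strata of $(X,D)$ and a finite affine covering. By Lemma 2.1(iii), the $i$th cohomology of $\operatorname{Tot}\Omega^\sharp$ is $H\otimes\mathcal B$. Hence that of its completion is $H\otimes\widehat{\mathcal B}$. A class $v\in\mathrm{Fil}^rH$ is represented by a cocycle in $\operatorname{Tot}\mathrm{Fil}^r\Omega^{\inf}$. By (2.2), $Fv\in H\otimes n^r\widehat{\mathcal B}$. This proves (i).

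For (ii), we may assume $r\ge1$. Take $m>\max(r,\dim X)$ and cocycles $e_j$ representing a basis of $H$. Lift them to cocycles $\tilde e_j$ of $\operatorname{Tot}(\Omega_P/\mathrm{Fil}^m)$. Then
$$\varphi(\tilde e_j)\equiv\sum_lb_{lj}e_l+d\eta_j\pmod{n^r\operatorname{Tot}\Omega^\sharp},$$
where the $b_{lj}\in\mathcal B$ give the matrix of $F$ modulo $n^r$. Only finitely many symbols and regular arrays occur here. We may therefore spread out over some $\mathbb Z[1/N]$ and put $n=p$ for any large prime $p$.

For $p>m$, the complex $\Omega_P/\mathrm{Fil}^m$ becomes the truncated divided power de Rham complex of the embedding $P\to A$, and $[a]\mapsto[a]^p$ is a lift of Frobenius. So the specialized map $\varphi$ computes the crystalline Frobenius modulo $p^r$ (see [BO, §7]). Thus $(b_{lj}(p))$ is the matrix of $F_p$ modulo $p^r$, which proves (ii). ∎

## 3. Proof of Theorem 1.2

For $0<k<n$, put $w(n,k)=(-1)^{k-1}\binom nk/n$. This is a regular array. Consider the sums (1.2) with at most $b$ denominators, whose summand is further multiplied by finitely many factors $w(n,K_j)$. Here the $K_j$ are linear forms with $0<K_j<n$ on $\Delta(n)$. Let $\mathcal W_b$ be the span of these sums. Then $\mathcal W_b\subset n^{-b}\mathcal B$.

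**Lemma 3.1.** *A regular sum with $b$ denominators lies in $\mathcal W_0+n^r\mathcal W_b$ for every $r\ge0$.*

*Proof.* After splitting the range, each denominator has the form $N=in+k$, with $i$ fixed and $0<k<n$. Write $w=w(n,k)$. From $kw=\sum_{j<k}(-1)^j\binom nj$ we get
$$1-Nw=n\Big(\sum_{0<j<k}w(n,j)-iw\Big).$$
Now substitute $1/N=w\sum_{j<r}(1-Nw)^j+(1-Nw)^r/N$. ∎

Let $x$ and $y=(y_1,\ldots,y_b)$ be tuples of variables, and let $f(x,y)$ be a polynomial with $f(0,y)=1$. Every element of $\mathbb Q[x^{\pm1},y,1/f]$ has a Laurent expansion in $x$ with coefficients in $\mathbb Q[y]$. We write $\operatorname{CT}$ for its constant term in $x$. By the binomial and multinomial theorems, the coefficients in a box of size $Cn$ form an array without denominators. The following converse is the usual method of coefficients (cf. [BLS]).

**Lemma 3.2.** *Let $T(n,\mathbf k)$ be the summand in* (1.2), *with all $N_l>0$, and let $K_1,\ldots,K_m$ be linear forms. Put $x=(t,x_1,\ldots,x_e,z_1,\ldots,z_m)$. There are a polynomial $f$ with $f(0,y)=1$, an element $R\in\mathbb Q[x^{\pm1},y,1/f]$, and a Laurent monomial $u$ in the $x_i$ and $z_j$, such that*
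$$\int_{[0,1]^b}\operatorname{CT}\big((u/t)^nhR\big)\,dy=\sum_{\mathbf k\in\Delta(n)}T(n,\mathbf k)\,[z_1^{K_1}\cdots z_m^{K_m}]\,h$$
*for all large $n$ and all polynomials $h(z)$.*

*Proof.* Take $u=(\prod x_i\prod z_j)^{-C}$ with $C$ large, and put
$$R=\sum_{n\ge n_0}\sum_{\mathbf k\in\Delta(n)}\Big(\frac{c_0t}u\Big)^nc_1^{k_1}\cdots c_d^{k_d}\prod_i\frac{(1+x_i)^{L_i}}{x_i^{L_i'}}\prod_jz_j^{-K_j}\prod_ly_l^{N_l-1}.$$
This is a power series, and the required formula is clear. The lattice points $(n,\mathbf k)$ form a finite disjoint union of translates of free monoids, and every generator has $n>0$. Summing the geometric series shows that $R$ is rational, with a denominator of the required kind. ∎

Next we recall the Mellin transform (cf. [LS]). Let $U$ be smooth and affine of dimension $d$, let $Y$ be a simple normal crossings divisor, and let $\mathbf g=(g_1,\ldots,g_m)$ be units on $U$. Write $\Omega(U,Y)$ for the forms whose pull-backs to the components of $Y$ vanish. Put
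$$M(U,Y,\mathbf g)=\Omega^d(U)[s_1,\ldots,s_m]\Big/\Big(d+\sum_is_i\frac{dg_i}{g_i}\Big)\Omega^{d-1}(U,Y)[s_1,\ldots,s_m].$$
For a single unit $g$, we write $s=s_1$ and let $\Lambda$ be the localization of $\mathbb Q[s]$ at $(s)$. The map $\mathsf T:q(s)\omega\mapsto q(s+1)g\omega$ is then an automorphism of $M(U,Y,g)$.

**Lemma 3.3.** *Let $M=M(U,Y,g)$. Then $M_\Lambda=M\otimes_{\mathbb Q[s]}\Lambda$ is finitely generated over $\Lambda$. For $v\in M$ and $n_0$ large, its submodule $\sum_{j\ge n_0}\Lambda\mathsf T^jv$ is free.*

*Proof.* The operators $s$ and $\mathsf T^{\pm1}$ generate the ring of differential operators on $\mathbb G_m$. The module $M$ is an iterated extension of subquotients of direct images under $g$ of the structure sheaves of the strata. By Bernstein's theorem it is holonomic. So it is finitely generated over this ring, and each $v$ is killed by an operator $\sum_{i=0}^eq_i(s)\mathsf T^i$ with $q_0q_e\ne0$. Choose $e$ minimal. For all $j\in\mathbb Z$,
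$$\sum_{i=0}^eq_i(s+j)\,\mathsf T^{i+j}v=0.$$
For large $|j|$, both $q_0(s+j)$ and $q_e(s+j)$ are units of $\Lambda$. This gives finite generation. It also shows that $\mathsf T^{n_0}v,\ldots,\mathsf T^{n_0+e-1}v$ generate the stated submodule. They are independent because $e$ is minimal. ∎

For the rest of this section, let $L=\mathbb Q[x_1^{\pm1},\ldots,x_d^{\pm1}]$, $\mathcal O=L[1/f]$ and $U=\operatorname{Spec}\mathcal O$. Put $t=x_d$ and $\theta_i=x_i\,\partial/\partial x_i$. Using the form $dx_1\cdots dx_d/(x_1\cdots x_d)$, we identify
$$M=M(U,\emptyset,1/t)=\mathcal O\Big/\sum_{i<d}\theta_i\mathcal O,\qquad s=\theta_d,\qquad\mathsf T=t^{-1}.$$
Let $[R]_k$ be the class of $R\in\mathcal O$ in $H_k=M/s^kM$. We apply this map to sequences term by term. By Lemma 2.3, used $k$ times, there are a constant $C$ and a finite-dimensional space $E\subset\mathcal O$ with
$$n^C\mathcal O^\sharp\subset E\otimes\mathcal B+\sum_{i<d}\theta_i\mathcal O^\sharp+\theta_d^k\mathcal O^\sharp.\tag{3.1}$$
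So $[\,\cdot\,]_k$ maps $\mathcal O^\sharp$ into $H_k\otimes n^{-C}\mathcal B$, and it extends continuously to $\widehat{\mathcal O^\sharp}$. By successive approximation, (3.1) also holds for the completions.

Let $\phi:\mathcal O\to\widehat{\mathcal O^\sharp}$ be the lift $x_i\mapsto x_i^n$. We shall use the analogue of Dwork's left inverse of $\phi$. Define
$$\psi:L^\sharp\to L\otimes\mathcal B,\qquad\sum u(n,\mathbf k)x^{\mathbf k}\mapsto\sum u(n,n\mathbf k)x^{\mathbf k}.$$
The last sum has a bounded number of terms. Since $\phi(f)\equiv f^n\pmod n$, we have $\mathcal O^\sharp/n^r=(L^\sharp/n^r)[1/\phi(f)]$. Also $\psi(\phi(f)\omega)=f\psi(\omega)$. Hence $\psi$ extends to compatible maps
$$\psi_r:\mathcal O^\sharp/n^r\to\mathcal O\otimes\mathcal B/n^r.$$
For any linear map $\ell$ from $\mathcal O$ to a finite-dimensional space, we write $\ell(\psi\omega)=\lim_r\ell(\psi_r\omega)$. The coordinates of this vector lie in $\widehat{\mathcal B}$.

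**Lemma 3.4.** *Suppose that $k=1$ or that $1-t$ divides $f$. Then $F_k[R]_k=[\phi R]_k$ defines an automorphism of $H_k\otimes\widehat{\mathcal S}$, and the entries of $F_k^{\pm1}$ lie in $\Phi(\mathcal P)$. Moreover,*
$$[\omega]_k=F_k[\psi\omega]_k\qquad\text{for all }\omega\in\mathcal O^\sharp.\tag{3.2}$$

*Proof.* Consider $U\times\mathbb G_m^{k-1}$ relative to the divisors $y_i=1$ and $y_i=t$. For each $i$, the relative cohomology of $(\mathbb G_m,\{1,t\})$ has a basis consisting of $e_i=dy_i/y_i$ and the function $e_i'=1$ on the face $y_i=t$. The differential sends $e_i$ to $\pm e_i'\,dt/t$. So the relative de Rham complex is quasi-isomorphic to its subcomplex
$$\Omega_U[s_1,\ldots,s_{k-1}]/(s_1^2,\ldots,s_{k-1}^2)\cdot e_1\cdots e_{k-1},\qquad s_ie_i=\pm e_i',$$
whose differential is $d-(\sum s_i)\,dt/t$. The part symmetric in the $s_i$ is $\Omega_U[s]/(s^k)$ with $s=\sum s_i$, and its top cohomology is $H_k$. Thus $H_k$ is a direct summand of the motive of this pair.

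The lift $x_i\mapsto x_i^n$, $y_i\mapsto y_i^n$ respects all the faces. So it induces $F$, and (3.1) shows that $F=n^{d+k-1}F_k$ on $H_k$. This gives the first assertion.

Let $J_i\subset\mathcal O^\sharp/n^r$ consist of the fractions $\omega/\phi(f)^j$, where $\omega\in L^\sharp$ involves only monomials $x^{\mathbf m}$ with $n\nmid m_i$. Dividing the coefficients of $\omega$ by $m_i$ gives a regular array, and $n$ divides $\theta_i\phi(f)$. Hence $J_i=\theta_iJ_i+nJ_i$, and so $J_i=\theta_iJ_i$. For any $\omega\in\mathcal O^\sharp$, the difference $\omega-\phi\psi_r\omega$ lies in
$$\sum_iJ_i=\sum_{i<d}\theta_iJ_i+\theta_d^kJ_d.$$
Therefore (3.2) holds modulo $n^{r-C}$ for every $r$. ∎

*Proof of Theorem* 1.2. By Lemma 3.1 and the equality $\Phi(\mathbb L)=n$, it suffices to treat a sum $a$ without denominators. By Lemma 3.2 and a monomial change of variables,
$$a(n)=\lambda(t^{-n}R),$$
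where $R\in\mathcal O$ and $\lambda$ is a linear functional that kills every $\theta_i\mathcal O$. We may assume that $1-t$ divides $f$.

Let $\overline M$ be $M_\Lambda$ modulo its torsion, and put $\overline H_k=\overline M/s^k\overline M$. By Lemma 3.3, the module $V=\sum_{j\ge n_0}\Lambda\,t^{-j}R$ embeds in $\overline M$. By the Artin–Rees lemma, $V\cap s^k\overline M\subset sV$ for some $k$. Since $\lambda$ factors through $M/sM$, there is a functional $\mu$ on $\overline H_k$ that agrees with $\lambda$ on $V$. Now (3.2) gives
$$a=\mu[t^{-n}R]_k=\mu F_k[t^{-1}\psi R]_k.\tag{3.3}$$

We claim that $F_k$ descends to $\overline H_k\otimes\widehat{\mathcal S}$. The maps $F_k$ are compatible as $k$ varies, and $sF_k=nF_ks$. If $s^ev=0$ in $M_\Lambda$, then $s^e$ kills $F_{k+e}[v]_{k+e}$. As $\overline M$ is free, the image of this vector in $\overline H_{k+e}\otimes\widehat{\mathcal S}$ is divisible by $s^k$. This proves the claim.

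Choose a basis $v_i$ of $\overline H_k$, and let $\ell_i(Q)$ be the $i$th coordinate of $t^{-1}Q$ for $Q\in\mathcal O$. Then (3.3) becomes
$$a=\sum_i\mu(F_kv_i)\,\ell_i(\psi R).$$
The kernel of $M\to\overline M$ is the $\mathbb Q[s]$-torsion of $M$, which is stable under $t^{-1}$. So each $\ell_i$ vanishes on the kernel of $\mathcal O\to\overline M$.

Fix $r'\ge1$. We have $\psi_{r'}R\in W\otimes\mathcal B/n^{r'}$ for some finite-dimensional $W\subset\mathcal O$. For $K$ large, the image of $W$ in $\overline M$ injects into $\overline H_K$. Hence there are functionals $\ell_i'$ on $H_K$ that agree with $\ell_i$ on $W$. Using (3.2) again, we get
$$\ell_i(\psi R)\equiv\ell_i'[\psi R]_K=\ell_i'F_K^{-1}[R]_K\pmod{n^{r'}\widehat{\mathcal B}}.$$
The elements $\mu(F_kv_i)$ do not depend on $r'$. So for $r'$ large,
$$a\equiv\sum_i\mu(F_kv_i)\;\ell_i'F_K^{-1}[R]_K\pmod{n^r\widehat{\mathcal B}}.$$
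The right-hand side lies in $\Phi(\mathcal P)$ by Lemma 3.4. ∎

## 4. Proof of Theorem 1.3

Let $G^1=\ker\mathbb L$ and $\Gamma=G^1(\mathbb C)$. We shall make $\Gamma$ act on binomial sums and show that $\Phi$ is equivariant.

Let $M=M(U,Y,\mathbf g)$. The quotient $M/(s_1,\ldots,s_m)^kM$ is the top cohomology of $(U,Y)$ with coefficients in the pull-back under $\mathbf g$ of the truncated logarithm sheaf of $\mathbb G_m^m$. This sheaf is motivic and is functorial for homomorphisms of tori (see [HK, §4]). For $m=1$, its construction is the one used in Lemma 3.4. Hence these quotients are motives. Up to Tate twists, which $\Gamma$ does not see, the following are morphisms of motives: the transition maps in $k$, multiplication by $s_i$, pull-backs, residues, Künneth maps, and the specializations
$$M(U,Y,\mathbf g)\to M\big(U,Y,\textstyle\prod g_i^{m_i}\big),\qquad s_i\mapsto m_is.\tag{4.1}$$
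So $\Gamma$ acts on
$$M^\wedge=\varprojlim_k\big(M/(s_1,\ldots,s_m)^kM\big)\otimes\mathbb C,$$
compatibly with all these maps. For $m=1$, Lemma 3.3 gives $M^\wedge=M\otimes_{\mathbb Q[s]}\mathbb C[[s]]$.

Let $\mathcal A$ be the ring of Laurent series in $\varpi$, with coefficients in $\mathbb Q[y_1,y_2,\ldots,\tau_1^{\pm1},\tau_2^{\pm1},\ldots]$, that involve finitely many variables and are algebraic over $\mathbb Q(\varpi,y,\tau)$. For $h\in\mathcal A$, define $\int h\in\mathbb Q((\varpi))$ by taking the constant term in each $\tau_j$ and integrating each $y_l$ over $[0,1]$.

**Lemma 4.1** (Ayoub [A, §1.2]). *The kernel of $\int$ is spanned by the elements*
$$\tau_j\frac{\partial h}{\partial\tau_j}\qquad\text{and}\qquad\frac{\partial h}{\partial y_l}-h|_{y_l=1}+h|_{y_l=0}\qquad(h\in\mathcal A).\tag{4.2}$$

We call $(U,Y,g)$ a *standard triple* if
$$U=\operatorname{Spec}\mathbb Q[x^{\pm1},y,1/f],\qquad f(0,y)=1,\qquad Y=\Big\{\prod_ly_l(1-y_l)=0\Big\},\qquad g=u/t.$$
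Here $t$ is one of the variables $x$, and the unit $u$ is a product of integer powers of $x_i$ and $1+x_i$, taken over the other variables $x_i$. By Stokes' formula, there is a map
$$\sigma:M(U,Y,g)\to\mathcal S,\qquad s^jR\,\frac{dx}x\,dy\mapsto n^j\int_{[0,1]^b}\operatorname{CT}(g^nR)\,dy.$$
Put $\mathcal S'=\mathcal S\otimes_{\mathbb Q[n]}\mathbb C[[n]]$ and $\mathcal B'=\mathcal B\otimes_{\mathbb Q[n]}\mathbb C[[n]]$. By flatness, $\mathcal B'\subset\mathcal S'$ and
$$\mathcal S'/n^r\mathcal B'=(\mathcal S/n^r\mathcal B)\otimes\mathbb C.$$

**Lemma 4.2.** *There is a $\mathbb C[[n]]$-linear action of $\Gamma$ on $\mathcal S'$ for which $\sigma:M(U,Y,g)^\wedge\to\mathcal S'$ is equivariant for every standard triple.*

*Proof.* By Lemma 3.2, the images of the maps $\sigma$ span $\mathcal S$. Let $M$ be the direct sum of the modules of finitely many standard triples, and let $\mathcal N=\ker(M\to\mathcal S)$. It suffices to show that $\mathcal N^\wedge\subset M^\wedge$ is stable under $\Gamma$.

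Fix a large integer $E$. In each triple, substitute $x_j=\varpi\tau_j$ for the variables other than $t$, and put $t=u\varpi^E$. This gives a homomorphism $\rho:\mathcal O(U)\to\mathcal A$ with $\rho(g)=\varpi^{-E}$. Expanding $R$ in powers of $t$, we find
$$\int\rho(R)=\sum_{n\in\mathbb Z}\varpi^{En}\int_{[0,1]^b}\operatorname{CT}(g^nR)\,dy.\tag{4.3}$$

For a fixed set of variables, the algebraic power series in $\varpi$ form the henselization along $\varpi=0$. So $\mathcal A$ is a filtered union of rings $\mathcal O(X)$, with $X$ affine and étale over $\mathbb G_m^{1+c}\times\mathbb A^b$ for varying $b$ and $c$. The second element in (4.2) is the $y_l$-derivative of
$$h-y_l\,h|_{y_l=1}-(1-y_l)\,h|_{y_l=0},$$
and these expressions are exactly the multiples of $y_l(1-y_l)$ in $\mathcal A$. Hence the quotient of $\mathcal A$ by (4.2) is
$$\varinjlim_XM(X,Y,\varpi^{-E}),$$
with $s$ acting as $E^{-1}\varpi\,\partial/\partial\varpi$. For $X$ large, $\rho$ induces a map $M\to M(X,Y,\varpi^{-E})$. On each summand it is, up to a constant, a Künneth map for the added variables followed by a pull-back. So it is equivariant after completion.

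Let $\mathcal N_0\subset M$ consist of the elements whose associated sequence vanishes for all $n\in\mathbb Z$. By (4.3) and Lemma 4.1, $\mathcal N_0$ is the kernel of the map from $M$ to the colimit. By Lemma 3.3, after localization at $(s)$ it is already the kernel for a single $X$. Completion is exact on finitely generated $\Lambda$-modules. Thus $\mathcal N_0^\wedge$ is the kernel of an equivariant map, and it is stable.

Finally, the sequence of an element of $M$ vanishes for $n\ll0$. So it vanishes for all large $n$ exactly when a nonzero polynomial in $n$ kills it. Thus $\mathcal N/\mathcal N_0$ is the torsion of $M/\mathcal N_0$. It follows that $\mathcal N^\wedge$ is the preimage of the torsion of $M^\wedge/\mathcal N_0^\wedge$, which is stable. ∎

**Lemma 4.3.** *The action of $\Gamma$ preserves $\mathcal B'$.*

*Proof.* By Lemma 3.1 with $r=b$, it suffices to show that $\Gamma\mathcal W_b\subset n^{-b}\mathcal B'$ for every $b\ge0$. By Lemma 3.2, the space $\mathcal W_b$ is spanned by sequences
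$$\beta(R)=\int_{[0,1]^b}\operatorname{CT}\bigg(g^nR\prod_{j=1}^m\frac{(1+z_j)^n-1-z_j^n}n\bigg)dy,$$
where $(U,Y,g)$ is a standard triple. We may assume that the $1+z_j$ are units on $U$.

Let $M$ be the module attached to $(U,Y)$ and the $2m+1$ units $g$, $z_j$ and $1+z_j$. Expanding the product writes $\beta$ as a sum of $3^m$ maps $\pm n^{-m}\sigma$. They belong to the standard triples $(U,Y,gh_1\cdots h_m)$ with $h_j\in\{1+z_j,1,z_j\}$. Composing with (4.1), we extend $\beta$ to an equivariant map $M^\wedge\to\mathcal S'$.

Consider the value of $\beta$ on a monomial in the $s_i$ times any $R'\in\mathcal O(U)$. If the monomial involves neither of the variables attached to $z_j$ and $1+z_j$, then the $j$th factor in the product is unchanged. Otherwise that factor becomes $0$, $-n^iz_j^n$ or $n^i(1+z_j)^n$, with $i\ge0$. In all cases its coefficients form a regular array. The integration introduces $b$ denominators, so $\beta(M)\subset n^{-b}\mathcal B$.

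The map on $M^\wedge$ factors continuously through a finitely generated $\mathbb C[[s]]$-module, in which every submodule is closed. Hence the $\Gamma$-stable set $\beta(M^\wedge)$ lies in $n^{-b}\mathcal B'$. ∎

Let $\Gamma$ act on $\mathcal P\otimes\mathbb C$ by $(\gamma\xi)(\gamma')=\xi(\gamma^{-1}\gamma')$. This action fixes $\mathbb L$ and preserves each $\mathrm{Fil}^r$.

**Lemma 4.4.** *For every $r$, the map $\Phi:\mathcal P\otimes\mathbb C\to\mathcal S'/n^r\mathcal B'$ is $\Gamma$-equivariant.*

*Proof.* By Lemma 2.4, the ring $\mathcal P$ is spanned by the products of powers of $\mathbb L$ with the functions $\gamma\mapsto\lambda(\gamma^{-1}v)$. Here $v\in H=H^d(U)$ with $U=\operatorname{Spec}\mathcal O$ of type (b), and $\lambda\in H^\vee$. These functions depend equivariantly on $v$. If $R\in\mathcal O$ represents $v$, then Lemma 3.4 with $k=1$ gives
$$\lambda(F^{-1}v)=n^{-d}\lambda(\psi R).$$
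So we must show, for every $r\ge1$, that $R\mapsto\lambda(\psi_rR)$ induces an equivariant map $H\otimes\mathbb C\to\mathcal B'/n^r$.

Let $u$ be a Laurent monomial, and consider the standard triple $(U\times(\mathbb G_m\setminus\{1\}),\emptyset,u/t)$, where $t$ is a new variable. Partial fractions in $t$ show that its map $\sigma$ factors through the residue at $t=1$. This residue is a surjection onto $M(U,\emptyset,u)$, and the induced map is $R\mapsto\pm\operatorname{CT}(u^nR)$. By Lemma 4.2, this map is equivariant. Take $u=x^{-\mathbf m}$ and use (4.1). We find that $R\mapsto[x^{n\mathbf m}]R$ defines an equivariant map to $\mathcal B'/n^r$ from the complexification of the motive
$$H'=M(U,\emptyset,x)/(s_1,\ldots,s_d)^r=\mathcal O/(\theta_1,\ldots,\theta_d)^r\mathcal O.$$

Choose a finite-dimensional space $E\subset\mathcal O$ that maps onto $H'$. Then choose a finite-dimensional $W\subset\mathcal O$ with $\psi_rE\subset W\otimes\mathcal B/n^r$. Laurent coefficients separate the elements of $W$, so on $W$ the functional $\lambda$ equals a finite sum $\sum c_{\mathbf m}[x^{\mathbf m}]$.

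Since $f(0)=1$, the map $\omega\mapsto\sum_{\mathbf m}([x^{n\mathbf m}]\omega)x^{\mathbf m}$ sends $\mathcal O^\sharp$ to Laurent series over $\mathcal B$. It agrees with $\psi$ on $L^\sharp$, and it turns multiplication by $\phi(f)$ into multiplication by $f$. So it reduces to $\psi_r$ modulo $n^r$. Therefore
$$\lambda(\psi_rR)\equiv\sum_{\mathbf m}c_{\mathbf m}[x^{n\mathbf m}]R\pmod{n^r\mathcal B}\qquad\text{for all }R\in E.$$
Thus our map becomes equivariant after composition with the surjection of motives $H'\to H$. Hence it is equivariant. ∎

*Proof of Theorem* 1.3. The map (1.5) is well defined by Theorem 1.1 and surjective by Theorem 1.2. It remains to prove injectivity.

Deligne's splitting of the Hodge filtration gives a cocharacter $h:\mathbb G_m\to G_{\mathbb C}$ with $\mathbb L(h(z))=z$. Every point of $G_{\mathbb C}$ is uniquely of the form $\gamma h(z)$ with $\gamma\in G^1_{\mathbb C}$. If $v$ has degree $j$ for the splitting, then $\lambda(\gamma h(z)v)=z^j\lambda(\gamma v)$. Hence
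$$\mathcal P\otimes\mathbb C=\mathcal O(G^1_{\mathbb C})[\mathbb L^{\pm1}],\qquad\mathrm{Fil}^r\mathcal P\otimes\mathbb C=\mathbb L^r\,\mathcal O(G^1_{\mathbb C})[\mathbb L].$$
So $\Phi$ induces a ring homomorphism
$$\mathcal O(G^1_{\mathbb C})=(\mathrm{Fil}^0\mathcal P/\mathrm{Fil}^1\mathcal P)\otimes\mathbb C\longrightarrow(\mathcal B/n\mathcal B)\otimes\mathbb C.\tag{4.4}$$
Its kernel is a proper ideal, because evaluation at a large prime shows that $1\notin n\mathcal B$. By Lemma 4.4, the kernel is stable under all left translations. The group $G^1_{\mathbb C}$ is reduced and acts transitively on itself, so the kernel is zero.

Now let $\Phi(\xi)\in n^r\widehat{\mathcal B}$, and suppose that $\xi\in\mathrm{Fil}^j\mathcal P$ with $j<r$. The class of $\mathbb L^{-j}\xi$ lies in the kernel of (4.4), so $\xi\in\mathrm{Fil}^{j+1}\mathcal P$. By induction, $\xi\in\mathrm{Fil}^r\mathcal P$. This proves (1.5). The cases $r=0$ and $r=1$ together show that (4.4) is an isomorphism. ∎

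*Remark* 4.1. Take $R=1/(1-2t)$ and $g=1/t$. Then $\Gamma$ acts on $\sigma(R)=2^n$ through the Kummer motive of $2$, by $2^n\mapsto e^{cn}2^n$ with $c\in\mathbb C$ arbitrary. This preserves the congruence $2^n\equiv2$ modulo $n$, but not modulo $n^2$. So Fermat's congruence has a certificate, while Wieferich's has none.

## References

[AKR] T. G. Abbott, K. S. Kedlaya and D. Roe, *Bounding Picard numbers of surfaces using $p$-adic cohomology*, Sémin. Congr. 21, Soc. Math. France, 2010, 125–159.

[A] J. Ayoub, *La version relative de la conjecture des périodes de Kontsevich–Zagier revisitée*, Tohoku Math. J. 71 (2019), 465–485.

[BO] P. Berthelot and A. Ogus, *Notes on Crystalline Cohomology*, Princeton Univ. Press, 1978.

[B] F. Beukers, *Supercongruences using modular forms*, Algebra Number Theory 20 (2026).

[BV] F. Beukers and M. Vlasenko, *Dwork crystals I*, Int. Math. Res. Not. 2021, 8807–8844.

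[Bh] B. Bhatt, *Completions and derived de Rham cohomology*, arXiv:1207.6193.

[BLS] A. Bostan, P. Lairez and B. Salvy, *Multiple binomial sums*, J. Symbolic Comput. 80 (2017), 351–386.

[CLM] B. Chiarellotto, C. Lazda and N. Mazzari, *The filtered Ogus realisation of motives*, J. Algebra 527 (2019), 348–365.

[G] I. M. Gessel, *A combinatorial proof of the multivariable Lagrange inversion formula*, J. Combin. Theory Ser. A 45 (1987), 178–195.

[GZ] V. J. W. Guo and W. Zudilin, *A $q$-microscope for supercongruences*, Adv. Math. 346 (2019), 329–358.

[Ha] R. Hartshorne, *On the De Rham cohomology of algebraic varieties*, Publ. Math. IHÉS 45 (1975), 5–99.

[H] D. Harvey, *Computing zeta functions of arithmetic schemes*, Proc. London Math. Soc. 111 (2015), 1379–1401.

[HK] A. Huber and G. Kings, *Polylogarithm for families of commutative group schemes*, J. Algebraic Geom. 27 (2018), 449–495.

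[HM] A. Huber and S. Müller-Stach, *Periods and Nori Motives*, Springer, 2017.

[KZ] M. Kontsevich and D. Zagier, *Periods*, in: Mathematics Unlimited, 2001 and Beyond, Springer, 2001, 771–808.

[LS] F. Loeser and C. Sabbah, *Équations aux différences finies et déterminants d'intégrales de fonctions multiformes*, Comment. Math. Helv. 66 (1991), 458–503.

[LTYZ] L. Long, F.-T. Tu, N. Yui and W. Zudilin, *Supercongruences for rigid hypergeometric Calabi–Yau threefolds*, Adv. Math. 393 (2021), 108058.

[M] E. Mortenson, *Supercongruences for truncated ${}_{n+1}F_n$ hypergeometric series with applications to certain weight three newforms*, Proc. Amer. Math. Soc. 133 (2005), 321–330.

[RV] F. Rodriguez-Villegas, *Hypergeometric families of Calabi–Yau manifolds*, Fields Inst. Commun. 38, Amer. Math. Soc., 2003, 223–231.

[R1] J. Rosen, *The completed finite period map and Galois theory of supercongruences*, arXiv:1703.04248.

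[R2] J. Rosen, *Sequential periods of the crystalline Frobenius*, arXiv:1805.01885.

[Sc] A. J. Scholl, *Motives for modular forms*, Invent. Math. 100 (1990), 419–430.

[Su1] Z.-W. Sun, *Super congruences and Euler numbers*, Sci. China Math. 54 (2011), 2509–2535.

[Su2] Z.-W. Sun, *On sums involving products of three binomial coefficients*, Acta Arith. 156 (2012), 123–141.

[WZ] H. S. Wilf and D. Zeilberger, *An algorithmic proof theory for hypergeometric (ordinary and "$q$") multisum/integral identities*, Invent. Math. 108 (1992), 575–633.

[Z] D. Zeilberger, *A holonomic systems approach to special functions identities*, J. Comput. Appl. Math. 32 (1990), 321–368.
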